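\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rel}{rel}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[The Fej\'er--P\'olya conjecture]{Wiman--Valiron discs and the Fej\'er--P\'olya conjecture on gap series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a transcendental entire function $\sum c_jz^{\lambda_j}$ with $\lambda_j/j\to\infty$ takes every complex value infinitely often. No growth condition is assumed. More precisely, we determine the upper density of the nonzero Taylor coefficients of every entire function with a Borel exceptional value. For example, this upper density is $1$ for every zero-free entire function that is not a function of $z^d$ for any $d\ge2$.
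\end{abstract}

\maketitle

\section{Introduction}

For an entire function $f(z)=\sum a_nz^n$ put
\[
\Lambda(f)=\{n:a_n\neq0\},\qquad
\bar d(f)=\limsup_{n\to\infty}\frac{|\Lambda(f)\cap[0,n]|}{n}.
\]
Suppose that $f$ is transcendental and $\Lambda(f)=\{\lambda_0<\lambda_1<\cdots\}$. One says that $f$ has \emph{Fabry gaps} if $\lambda_j/j\to\infty$, that is, if $\bar d(f)=0$. The Fej\'er--P\'olya conjecture asserts that such a function takes every complex value infinitely often. This is Problem 2.13(a) in Hayman's collection \cite{HL} and Erd\H{o}s Problem 517 \cite{EP}. Parts (b) and (c) of Hayman's problem ask whether Fabry gaps exclude Borel exceptional values and deficient values.

We call $a\in\C$ \emph{Borel exceptional} in the classical sense: the exponent of convergence of the zeros of $f-a$ is smaller than the order $\ord f\in[0,\infty]$.

\subsection*{Previous results}
The known results need either stronger gaps or a growth restriction.

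If $\sum_{j\ge1}1/\lambda_j<\infty$, then $f$ takes every value (Fej\'er \cite{Fe}), does so infinitely often (Biernacki \cite{Bi}), and has no finite deficient value (Murai \cite{Mu}).

For $f$ of finite order the conjecture follows from P\'olya's work \cite{Po}, and deficient values are excluded by Fuchs's minimum modulus theorem \cite{Fu}. See \cite{Ha72} for functions of finite lower order. Pfluger and P\'olya \cite{PP} showed that if $f$ has finite order $k$ and a Borel exceptional value, then the density of $\Lambda(f)$ is one of $1/k,2/k,\dots,1$.

For unrestricted growth, Murai \cite{Mu} constructed a function with Fabry gaps for which $0$ has deficiency $1$. So part (c) fails.\footnote{The update to Problem 2.13 in \cite{HL} mentions (b) and (c) together when reporting Murai's work. His example concerns the deficiency. Our statement about (b) refers to the definition given above.}

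\subsection*{New results}
Write $\Lambda\bmod d$ for the set of residue classes modulo $d$ that meet $\Lambda$.

\begin{theorem}\label{main}
Let $f=Pe^g$, where $P\not\equiv0$ is entire of finite order and $g(z)=\sum g_kz^k$ is entire. Suppose that $\{k>\ord P:g_k\ne0\}$ is nonempty, and let $d$ be its greatest common divisor. Then
\[
\bar d(f)=\frac{|\Lambda(f)\bmod d|}{d}.
\]
In particular, $\bar d(f)\ge 1/d$.
\end{theorem}

The new case is that of transcendental $g$, which may grow arbitrarily fast.

\begin{corollary}[The Fej\'er--P\'olya conjecture]\label{FP}
A transcendental entire function with Fabry gaps takes every complex value infinitely often. Moreover, it has no Borel exceptional value.
\end{corollary}

\begin{proof}
Otherwise Hadamard's factorization gives $f-a=Pe^g$ for some $a$, where $P$ has finite order and $g$ is transcendental or a polynomial of degree greater than $\ord P$. Then $\bar d(f)=\bar d(f-a)>0$.
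\end{proof}

\begin{corollary}\label{zerofree}
Let $f$ be a nonconstant entire function without zeros, and let $d$ be the largest integer such that $f$ is a function of $z^d$. Then $\bar d(f)=1/d$.
\end{corollary}

This is the case $P=1$ of the theorem. Upper density cannot be replaced by lower density; see Section~\ref{sharp}.

\subsection*{Method}
Near a point of maximum modulus an entire function behaves like a monomial of some degree $\nu$. Macintyre \cite{Ma}, Bergweiler, Rippon and Stallard \cite{BRS}, and Bergweiler \cite{Be} studied the discs in which this holds. Their relative radius is almost $\nu^{-1/2}$, so one disc contains many oscillations of the monomial. We apply this to the exponent $g$, and the large size of the discs is essential.

The proof is a descent. In Section~\ref{gaps} we use Wiman--Valiron discs to show that the highest peaks of $|f|$ on a suitable circle have additive structure. This lets us convert missing coefficients into many approximate linear relations among rotations $f(\omega z)$. In Section~\ref{factor} we deduce that most of the growth of $f$ comes from a zero-free factor that is a function of $z^m$, and that $f$ is essentially supported on few residue classes modulo $m$. This part is a quantitative counterpart of the theorems of Borel, Bloch and Cartan on linear relations among zero-free functions. We then divide by the factor and repeat.

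Apart from textbook results, the proof is self-contained. We write $|\cdot|$ for cardinality and for the Euclidean norm. The numerical exponents are not optimized.

\section{The descent}\label{descent}

Fix $f=Pe^g$ as in Theorem~\ref{main}, and write $\Lambda=\Lambda(f)$ and $\bar d=\bar d(f)$. We may assume that $g(0)=0$. Fix $k>\ord P$ with $g_k\neq0$. We shall prove
\begin{equation}\label{goal}
\bar d\ \ge\ |\Lambda\bmod k|/k .
\end{equation}

This implies the theorem. The reverse inequality is trivial, so the periodic set $\Lambda+k\Z$ has density $\bar d$. For two admissible values of $k$, the intersection of the corresponding sets is periodic and contains $\Lambda$. It therefore also has density $\bar d$, and the two sets coincide. The common set is invariant under every admissible $k$, so it equals $\Lambda+d\Z$.

To prove \eqref{goal} we may assume $\bar d<1$. Fix $\eps_0\in(\bar d,1)$, and fix $\gamma\in(0,\frac1{10})$ with $\ord P<(1-4\gamma)k$. Constants $C,c>0$ depend only on these fixed data.

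A \emph{subseries} of $g$ is obtained by deleting any set of terms of its Taylor series. All subseries are bounded by one constant on $|z|\le e$. For entire $u$ put
\[
b_u(y)=\log\max_{|z|=e^y}|u(z)|.
\]
This function is convex and nondecreasing, or identically $-\infty$. Derivatives of convex functions are right derivatives.

A \emph{configuration} $(h,x,m,\eps)$ consists of a subseries $h$ of $g$, numbers $x>0$ and $\eps\ge\eps_0$, and $m\in\{1,2,\dots,\infty\}$, with the following properties. Write $F=Pe^h=\sum A_nz^n$.
\begin{itemize}
\item[(A)] Every exponent occurring in $g-h$ is at least $m$, and is either divisible by $m$ or greater than $x$. In particular $h=g$ if $m=\infty$.
\item[(B)] If $m<\infty$, there is $S\subset\Z/m\Z$ with $|S|\le\eps m$ such that $|A_n|e^{nx}\le e^{-x}$ whenever $n\bmod m\notin S$.
\end{itemize}
By (A), $A_n=a_n$ for $n<m$.

\begin{proposition}\label{reduction}
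There is $X_0$ with the following property. Let $(h,x,m,\eps)$ be a configuration with $x\ge X_0$ and $\eps\le1$, such that $h$ contains the term $g_kz^k$. Put $B=b_h(x)$. Then there is a configuration $(\tilde h,\tilde x,\tilde m,\tilde\eps)$ with
\[
\tilde x=x(1-B^{-0.001}),\qquad \tilde\eps=\eps+B^{-0.001},\qquad b_{\tilde h}(\tilde x)\le(1-\gamma)B .
\]
\end{proposition}

In this situation Cauchy's inequality gives, for large $x$,
\begin{equation}\label{Bx}
B\ge kx+\log|g_k|\ge x/2 .
\end{equation}

\begin{proof}[Proof of \eqref{goal}, assuming Proposition~\ref{reduction}]
Start from $(g,X,\infty,\eps_0)$ with $X$ large. Apply the proposition repeatedly, as long as the subseries contains $g_kz^k$. While $x\ge X/2$, the successive values $B_i$ of $B$ are at least $X/4$ and decrease geometrically. Hence $\sum B_i^{-0.001}\le CX^{-0.001}$. By induction, every configuration reached satisfies
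\[
x\ge X/2,\qquad \eps\le\eps_0+CX^{-0.001}\le1 .
\]
The $B_i$ cannot decrease geometrically forever. So we reach a configuration $(h,x,m,\eps)$ in which the exponent $k$ occurs in $g-h$. Since $k<x$, condition (A) shows that $m$ is finite and divides $k$.

Choose a finite set $\Lambda_0\subset\Lambda$, independent of $X$, that represents all of $\Lambda\bmod k$. We have $f=Fe^{g-h}$. The Taylor coefficients of $e^{g-h}$ are bounded by $C$. By (A), those of index at most $x$ vanish unless the index is divisible by $m$. Thus (B) gives
\[
|a_n|\le C(n+1)e^{-X/2}\qquad(n\le x,\ n\bmod m\notin S).
\]
For large $X$ this forces $\Lambda_0\bmod m\subset S$. Therefore
\[
|\Lambda\bmod k|/k\le|S|/m\le\eps_0+CX^{-0.001}.
\]
Let $X\to\infty$, and then let $\eps_0\downarrow\bar d$.
\end{proof}

Sections~\ref{discs}--\ref{factor} prove Proposition~\ref{reduction}.

\section{Growth estimates and Wiman--Valiron discs}\label{discs}

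Fix a configuration as in Proposition~\ref{reduction}. By \eqref{Bx}, $B$ is large and $1\le x\le2B$. All estimates below are for sufficiently large $X_0$, and all $O$ and $o$ terms are uniform in the configuration. Put
\begin{gather*}
\Delta=xB^{-0.001},\qquad \rho=xB^{-0.7},\qquad r_0=e^{-2B},\qquad Q=\exp(B^{0.994}),\\
B_*=(1-\tfrac32\gamma)B,\qquad \Pi=e^{(1-3\gamma)B}.
\end{gather*}
Thus $\tilde x=x-\Delta$. If $b_h(\tilde x)\le(1-\gamma)B$, we take $\tilde h=h$ and $\tilde m=m$, and we are done. So assume
\begin{equation}\label{big}
b_h(x-\Delta)>(1-\gamma)B .
\end{equation}

By \eqref{Bx} and the choice of $\gamma$,
\begin{equation}\label{Pbound}
|P(z)|\le e^{\Pi}\qquad(|z|\le e^x).
\end{equation}
Cauchy's estimate gives $|h'|\le Be^B$ on $|z|\le e^{x-\Delta/10}+5r_0$. Hence
\begin{equation}\label{local}
|h(z)-h(z')|\le1\qquad(|z|\le e^{x-\Delta/10},\ |z-z'|\le5r_0).
\end{equation}
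Also $|h|\le C$ and $|F|\le C$ on $|z|\le e$.

Let $\cU$ consist of $h$ and all functions $h(\omega z)-h(\omega'z)$ with $|\omega|=|\omega'|=1$. For $u\in\cU$ we have $u(0)=0$, $b_u(0)\le C$ and $b_u(x)\le B+1$. By convexity, for $0\le s\le y\le x$ and $t\ge B/2$,
\begin{equation}\label{shrink}
b_u(y)\le t\quad\Longrightarrow\quad b_u(y-s)\le t-\frac{sB}{3x}.
\end{equation}
Convexity and Schwarz's lemma also give, for $y\le x$,
\begin{equation}\label{slope}
b_u(y)\ge B/2\quad\Longrightarrow\quad b_u'(y)\ge\max\Bigl\{1,\frac B{3x}\Bigr\}.
\end{equation}
The convex function $\beta_u=\max\{b_u,0\}$ satisfies
\begin{equation}\label{slopeup}
0\le\beta_u'(y)\le 11B/\Delta\le 11B^{1.001}\qquad(y\le x-\Delta/10).
\end{equation}
Finally,
\begin{equation}\label{realpart}
e^{b_u(y)}\le 1+2B^2\max_{|z|=e^y}|\re u(z)|\qquad(y\le x-\Delta/5).
\end{equation}
Indeed, on this circle the Taylor terms of degree greater than $B^2$ contribute at most $1$, by Cauchy's inequality on $|z|=e^x$. Each other term has modulus at most $2\max|\re u|$.

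Call $y\in[x-\Delta,x-\Delta/5]$ \emph{regular} for $u$ if
\[
\beta_u'(y+\rho)-\beta_u'(y-\rho)\le B^{-0.1}/\rho .
\]
The next lemma is a uniform version, on a finite interval, of the convexity argument used in \cite{Ma,BRS,Be}.

\begin{lemma}\label{WV}
Let $u\in\cU$.

\textup{(i)} The points of $[x-\Delta,x-\Delta/5]$ that are not regular for $u$ form a set of measure at most $22xB^{-0.299}$.

\textup{(ii)} Let $y$ be regular for $u$, with $b_u(y)\ge B/2$. Put $\nu=b_u'(y)$, $G(\tau)=u(e^\tau)$ and $E(s)=\exp(b_u(y)+\nu(s-y))$. Then $\rho\nu\ge B^{0.3}/3$ and
\[
|G(\tau)|\le(1+o(1))E(\re\tau)\qquad(|\re\tau-y|\le\rho).
\]
If $|\re\tau-y|\le\rho/2$ and $|G(\tau)|\ge(1-o(1))E(\re\tau)$, then
\[
G^{(j)}(\tau+w)=(1+o(1))\,\nu^jG(\tau)e^{\nu w}\qquad(|w|\le\rho/5,\ j=0,1,2).
\]
\end{lemma}

\begin{proof}
By \eqref{slopeup}, the integral of $\beta_u'(y+\rho)-\beta_u'(y-\rho)$ over the interval is at most $22\rho B/\Delta$. Markov's inequality gives (i).

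In (ii), the bound on $\rho\nu$ follows from \eqref{slope}. Regularity gives $b_u(y+s)\le b_u(y)+\nu s+B^{-0.1}$ for $|s|\le\rho$, which is the upper bound for $|G|$. Hence $\psi(w)=G(\tau+w)e^{-\nu w}/G(\tau)$ satisfies $\psi(0)=1$ and $|\psi|\le1+o(1)$ on $|w|\le\rho/2$. By Parseval's identity, $\psi=1+o(1)$ on $|w|\le\rho/4$. Cauchy's estimates and $\rho\nu\to\infty$ finish the proof.
\end{proof}

We also need a standard consequence of Cartan's lemma.

\begin{lemma}\label{cartan}
Let $\phi$ be holomorphic with $|\phi|\le1$ on $|\zeta|\le12R$. Suppose that $|\phi|\le\kappa<1$ on a subset of $[-R,R]$ of measure at least $\mu R$, where $0<\mu\le1$. Then $|\phi|\le\kappa^{c/\log(2/\mu)}$ on $|\zeta|\le R$.
\end{lemma}

\begin{proof}
We use \cite[Chapter I, Theorem 11]{Le}. It says that if $\psi$ is holomorphic on $|w|\le2er$, $\psi(0)=1$ and $0<\eta<1$, then
\[
\log|\psi(w)|\ge-H\log\max_{|w'|\le 2er}|\psi(w')|,\qquad H=2+\log\frac{3e}{2\eta},
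\]
for $|w|\le r$ outside discs whose radii have sum at most $4\eta r$.

Let $M=|\phi(\zeta_1)|$ be the maximum of $|\phi|$ on $|\zeta|\le R$; we may assume $M>0$. Take $\psi(w)=\phi(\zeta_1+w)/\phi(\zeta_1)$, $r=2R$ and $\eta=\mu/17$. The exceptional discs cannot cover the given set, so $\kappa/M\ge M^H$.
\end{proof}

\section{Approximate linear relations}\label{relations}

In this section $U$ is a nonempty subset of the unit circle with $|U|\le B^2$. For $v\in\C^U$ put
\[
F_v(z)=\sum_{\omega\in U}v_\omega F(\omega z).
\]
Let $\rel(U,T)$ be the largest dimension of a subspace $\cW\subset\C^U$ such that
\begin{equation}\label{reldef}
|F_v(z)|\le e^{-T}|v|\qquad(v\in\cW,\ |z|\le1).
\end{equation}
Let $b_U(y)$ be the maximum of $b_u(y)$ over $u(z)=h(\omega z)-h(\omega'z)$ with $\omega,\omega'\in U$. Then \eqref{shrink} also holds for $b_U$.

The first lemma moves relations from a tiny disc to the unit disc. The relations may change, but their number does not decrease.

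\begin{lemma}[Transport]\label{transport}
Let $1\le|z_0|\le e^{x-\Delta/5}$ and $\lambda\ge e^{(1-2\gamma)B}$. Let $\cW\subset\C^U$ be a subspace such that
\[
|F_v(z)|\le e^{-\lambda}|v|\min_{\omega\in U}|e^{h(\omega z_0)}|\qquad(v\in\cW,\ |z-z_0|\le2r_0).
\]
Then $\rel(U,\lambda/B^6)\ge\dim\cW$.
\end{lemma}

\begin{proof}
Assume $\cW\neq0$. Put $j=|U|-\dim\cW+1$ and $R=e^{x-\Delta/10}$. For $|z|\le R$ define a linear map $M(z)$ from $\C^U$ to the Hardy space $H^2$ of the unit disc by
\[
(M(z)v)(\zeta)=e^{-2\Pi}\sum_{\omega\in U}v_\omega e^{-h(\omega z)}F(\omega(z+r_0\zeta)).
\]
It depends holomorphically on $z$, and $\|M(z)\|\le1$ by \eqref{Pbound} and \eqref{local}. Let $s_1(z)\ge s_2(z)\ge\cdots$ be its singular values. The function
\[
p(z)=\log\bigl\|{\textstyle\bigwedge^j}M(z)\bigr\|=\log\bigl(s_1(z)\cdots s_j(z)\bigr)
\]
is nonpositive, and is subharmonic or identically $-\infty$.

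For $|z-z_0|\le r_0$, apply $M(z)$ to the vectors $(v_\omega e^{h(\omega z)})_\omega$ with $v\in\cW$. The hypothesis and \eqref{local} give $s_j(z)\le e^{-\lambda}$, so $p(z)\le-\lambda$.

The Green function of $|z|<R$ with pole $z_0$ is at most $\log(2R/r_0)\le5B$ on $|z-z_0|=r_0$. At the origin it equals $\log(R/|z_0|)\ge\Delta/10$. The maximum principle gives $p(0)\le-\lambda/B^2$. Since $j\le B^2$, it follows that $s_j(0)\le\exp(-\lambda/B^4)$.

As $h(0)=0$, there is thus a subspace of dimension $\dim\cW$ whose unit vectors satisfy
\[
|F_v(z)|\le2\exp(2\Pi-\lambda/B^4)\le\exp(-\lambda/(2B^4))\qquad(|z|\le r_0/2).
\]
They also satisfy $|F_v|\le CB$ on $|z|\le e$. By the three circles theorem,
$|F_v|\le CB\exp(-\lambda/(6B^5))\le\exp(-\lambda/B^6)$ on $|z|\le1$.
\end{proof}

A \emph{cut of width $\lambda$ at $z_0$} is a partition $U=U^+\cup U^-$ into nonempty sets such that
\[
\min_{\omega\in U^+}\re h(\omega z_0)\ge\lambda+\max_{\omega\in U^-}\re h(\omega z_0).
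\]

\begin{lemma}[Splitting]\label{splitting}
Let $0\le y\le x-\Delta/5$ and $b_U(y+2/B)\le\log(T/B^4)$. Suppose that $U$ has a cut of width $\lambda\ge4e^{(1-2\gamma)B}$ at a point $z_0$ with $|z_0|=e^y$. Then
\[
\rel(U^+,\lambda/B^7)+\rel(U^-,\lambda/B^7)\ge\rel(U,T).
\]
\end{lemma}

\begin{proof}
Note that $\Pi\le\lambda\le T/B^4$. Let $\cW$ satisfy \eqref{reldef} and have dimension $\rel(U,T)$. Fix $\omega_1\in U^-$. For a unit vector $v\in\cW$, the function $e^{-h(\omega_1z)}F_v(z)$ is bounded by $Ce^{-T}$ on $|z|=1$, and by $\exp(3T/B^4)$ on $|z|=e^{y+2/B}$. Since $y+2/B\le2B$, the three circles theorem gives
\begin{equation}\label{extended}
|F_v(z)|\le|v|\,|e^{h(\omega_1z)}|\qquad(v\in\cW,\ |z|\le e^{y+1/B}).
\end{equation}

Write $v=v^++v^-$ according to the cut. The singular value decomposition of $v\mapsto v^+$ gives $\cW=\cW_1\oplus\cW_2$, with $|v^+|\ge e^{-\lambda/2}|v|$ on $\cW_1$ and $|v^+|\le e^{-\lambda/2}|v|$ on $\cW_2$.

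Let $v\in\cW_1$ and $|z-z_0|\le2r_0$. By \eqref{extended}, \eqref{Pbound} and \eqref{local},
\[
|F_{v^+}(z)|\le e^{2\Pi}|v|\max_{\omega\in U^-}|e^{h(\omega z_0)}|
\le e^{-\lambda/4}|v^+|\min_{\omega\in U^+}|e^{h(\omega z_0)}|.
\]
Lemma~\ref{transport} gives $\rel(U^+,\lambda/B^7)\ge\dim\cW_1$.

For $v\in\cW_2$ we have $|v^-|\ge|v|/2$, and on the unit disc
\[
|F_{v^-}|\le(e^{-T}+CBe^{-\lambda/2})|v|\le e^{-\lambda/4}|v^-|.
\]
Hence $\rel(U^-,\lambda/B^7)\ge\dim\cW_2$.
\end{proof}

\section{From gaps to relations}\label{gaps}

\begin{proposition}\label{start}
There are a positive integer $q\le Q$, equal to $m$ if $m\le Q$, and a nonempty set $U_0$ of $q$-th roots of unity, partitioned into blocks, with the following properties.
\begin{enumerate}
\item[(i)] $|U_0|\le B^{1.002}$. There are at most $B^{0.992}$ blocks, each with at most $B^{0.02}$ elements.
\item[(ii)] The set $D$ of all ratios of two distinct elements lying in the same block has at most $B^{0.05}$ elements.
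\item[(iii)] For some $T_0\ge e^{B_*}$,
\[
\rel(U_0,T_0)\ge(1-\eps-B^{-0.4})|U_0|,\qquad b_{U_0}(x-\Delta/2)\le\log T_0 .
\]
\end{enumerate}
\end{proposition}

The proof occupies this section.

\subsection{High points}
Choose $y_0\in[x-\Delta/3,x-\Delta/4]$, regular for $h$, with
\begin{equation}\label{avoid}
|b_h(y_0)-\log m|>B^{0.997}.
\end{equation}
By \eqref{big} and \eqref{slope}, condition \eqref{avoid} excludes a set of measure at most $6xB^{-0.003}=o(\Delta)$. So Lemma~\ref{WV}(i) shows that $y_0$ exists. Put
\begin{gather*}
G(\tau)=h(e^\tau),\qquad N=e^{b_h(y_0)},\qquad \nu=b_h'(y_0),\qquad E(y)=Ne^{\nu(y-y_0)},\\
V(y)=\max_\theta\re G(y+i\theta),\qquad \delta=\exp(-B^{0.996}),\qquad\delta_1=\exp(-B^{0.995}).
\end{gather*}
We have $e^{(1-\gamma)B}\le N\le e^B$ and $\max\{1,B/(3x)\}\le\nu\le11B^{1.001}$. For every fixed $j$,
\[
\delta^jN\ge e^{B_*}\ge e^{\gamma B}\Pi,\qquad B^jQ\delta_1=o(1),\qquad \delta=o(\delta_1^j).
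\]
We use these comparisons without further comment.

Fix a constant $K>0$ with $\bar d/\eps_0<1-e^{-K}$. Put
\[
J=[y_0,y_0+K/\nu],\qquad J^+=[y_0-1/\nu,y_0+(K+1)/\nu].
\]
Apply Lemma~\ref{WV} at a maximum point of $|G|$ on $\re\tau=y_0$. The argument of $e^{\nu w}$ makes full turns in the disc, so $V=(1+o(1))E$ on $J^+$.

Call $\tau=y+i\theta$, with $y\in J^+$, a \emph{high point} if $\re G(\tau)\ge V(y)-\delta N$. At a high point $G(\tau)=(1+o(1))E(y)$, and Lemma~\ref{WV} gives
\begin{equation}\label{high}
G^{(j)}(\tau+w)=(1+o(1))\,\nu^jE(y)e^{\nu w}\qquad(|w|\le\rho/5,\ j=0,1,2).
\end{equation}
Consequently, for some $\vartheta=o(1)$, in the interior of $J^+$,
\begin{equation}\label{convex}
V-(1-\vartheta)E\ \text{ is convex},\qquad V'=(1+o(1))\nu E.
\end{equation}
To see this, let $\theta$ be a maximizing angle at $y$. The function $s\mapsto\re G(s+i\theta)-(1-\vartheta)E(s)$ touches $V-(1-\vartheta)E$ from below at $y$. By \eqref{high} its second derivative there is positive, for a suitable $\vartheta$. A continuous function with such a minorant at every point is convex, because after subtracting any affine function it has no interior local maximum. The same touching argument gives the formula for $V'$ where $V$ is differentiable, and hence everywhere by right continuity.

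\subsection{Crests}
Call $p\in\C$ a \emph{crest} if $|\re p-y_0|\le1/\nu$, $G'(p)=\nu N$, and
\[
\Bigl|\frac{G'(p+w)}{\nu Ne^{\nu w}}-1\Bigr|\le\frac1{10}\qquad(|w|\le\rho/8).
\]
The branch of $\log(G'(p+w)/(\nu N))$ vanishing at $w=0$ then differs from $\nu w$ by at most $0.11$. By Rouch\'e's theorem, it takes each value $\zeta$ with $|\zeta|\le\rho\nu/20$ exactly once in $|w|<\rho/10$. We obtain a holomorphic function $Z_p$ on this $\zeta$-disc, which contains $|\zeta|\le2B^{0.2}$, with
\[
G'(Z_p(\zeta))=\nu Ne^\zeta,\qquad Z_p(0)=p,\qquad |Z_p(\zeta)-p-\zeta/\nu|\le0.11/\nu .
\]
In particular $|Z_p'|\le 2/\nu$ for $|\zeta|\le B^{0.2}$.

If $p,p'$ are crests with $|p-p'|\le B^{0.1}/\nu$, uniqueness of the inverse shows that, for some integer $j$,
\begin{equation}\label{shift}
p'=Z_p(2\pi ij),\qquad Z_{p'}(\zeta)=Z_p(\zeta+2\pi ij)\quad(|\zeta|\le B^{0.2}).
\end{equation}
Hence the imaginary parts of distinct crests differ by at least $6/\nu$. The set of crests is $2\pi i$-periodic, and it has at most $2\nu\le B^{1.002}$ elements modulo $2\pi i$.

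Write $Z^*(\zeta)=\overline{Z(\bar\zeta)}$, and put $Y_p=\frac12(Z_p+Z_p^*)$. This function is holomorphic, equals $\re Z_p$ on the real axis, and depends only on $p$ modulo $2\pi i$. For any two crests, $|Y_p-Y_{p'}|\le3$ on $|\zeta|\le B^{0.2}$.

Call $p,p'$ \emph{matched} if the set
\[
\{\xi\in[-1,K+1]:|Y_p(\xi)-Y_{p'}(\xi)|\le2\delta^{1/3}\}
\]
has measure at least $B^{-3}$. For matched crests, Lemma~\ref{cartan} with $R=B^{0.1}$ gives
\begin{equation}\label{matched}
|Y_p(\zeta)-Y_{p'}(\zeta)|\le 3\delta^{c/\log B}\le\delta_1\qquad(|\zeta|\le B^{0.1}).
\end{equation}

\subsection{Choice of a circle}
Put $W=\delta^2N$. For $y\in J$ put
\[
t=V'(y),\qquad \xi=\log\frac t{\nu N}=\nu(y-y_0)+o(1),\qquad I=[t-W,t+W].
\]
Call an index $n$ \emph{null} if $|A_n|e^{ny}\le1$. We claim that some $y\in J$ has the following three properties.
\begin{itemize}
\item[(Y1)] $V'(y+s)-V'(y-s)\le B\nu^2Ns$ for $s=\delta^{1/2}$ and for $s=\delta^3$.
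\item[(Y2)] Any two crests with $|Y_p(\xi)-Y_{p'}(\xi)|\le2\delta^{1/3}$ are matched.
\item[(Y3)] At most $2W(\eps+1/B)$ integers in $I$ are not null.
\end{itemize}

Choose $y\in J$ at random, so that $E(y)$ is uniformly distributed on $[N,e^KN]$. The density of $y$ is at most $C\nu$. By \eqref{convex}, $t-(1-\vartheta)\nu E(y)$ is nondecreasing in $y$. Therefore $t$ has a density bounded by
\[
\frac{1+o(1)}{(e^K-1)\nu N},
\]
and $\xi$ has a bounded density. Also $t\le t_1$ for some $t_1=(1+o(1))e^K\nu N$.

The integral over $J$ of the left side of (Y1) is at most $Cs\nu N$. So (Y1) fails with probability $O(1/B)$. A union bound over the unmatched pairs shows that (Y2) fails with probability $O(\nu^2B^{-3})=o(1)$.

For (Y3) we use \eqref{avoid}. If $\log m<\log N-B^{0.997}$, then $m\le W/B$. By (B), at most $\eps(2W+m)$ indices in $I$ are not null, so (Y3) always holds.

Otherwise $m>t_1+W$, so that $A_n=a_n$ on $I$. We have
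\[
\int_0^{t_1}|\Lambda\cap[t-W,t+W]|\,dt\le2W(\bar d+o(1))t_1 .
\]
Since $\eps\ge\eps_0$, the probability that (Y3) fails is at most
\[
\frac{\bar d}{\eps_0(1-e^{-K})}+o(1).
\]
The first term is a constant smaller than $1$. This proves the claim.

Fix such a $y$ for the rest of the section. By (Y1),
\begin{equation}\label{quadratic}
V(y+s')\le V(y)+ts'+B\nu^2Ns^2\qquad(|s'|\le s,\ s\in\{\delta^{1/2},\delta^3\}).
\end{equation}

\subsection{Additive structure of the high points}
Let $\tau$ be a high point with $\re\tau=y$. For $|w|=\delta^{1/2}$, inequality \eqref{quadratic} gives
\[
\re G(\tau+w)\le\re G(\tau)+t\re w+2B\nu^2N\delta .
\]
Taylor's formula and \eqref{high} now imply
\begin{equation}\label{derivative}
|G'(\tau)-t|\le CB\nu^2N\delta^{1/2}.
\end{equation}
By \eqref{high} and Rouch\'e's theorem, $G'(p)=\nu N$ at some point $p=\tau-(y-y_0)+o(1/\nu)$. By \eqref{high} again, $p$ is a crest, and $\tau=Z_p(\zeta)$ for some $\zeta=\xi+o(1)$. Then \eqref{derivative} gives $|\zeta-\xi|\le CB\nu\delta^{1/2}$. Therefore
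\begin{equation}\label{near}
|\tau-Z_p(\xi)|\le\delta^{1/3}.
\end{equation}

Call a crest $p$ a \emph{top crest} if $0\le\im p<2\pi$ and $|Y_p(\xi)-y|\le\delta^{1/3}$, and put $\theta_p=\im Z_p(\xi)$. By \eqref{near}, the angle of every high point on $\re\tau=y$ is within $\delta^{1/3}$ of $\theta_p$ modulo $2\pi$, for some top crest $p$.

By (Y2), any two top crests are matched. Let $Y$ be the function $Y_p$ of one of them. By \eqref{matched}, every top crest $p$ satisfies
\begin{equation}\label{common}
|Y_p-Y|\le\delta_1\qquad\text{on }|\zeta|\le B^{0.1}.
\end{equation}

\begin{lemma}\label{structure}
The top crests can be partitioned into at most $B^{0.992}$ blocks, each of size at most $B^{0.02}$, with the following property. There is a set $D_0\subset\mathbb R$ with $|D_0|\le B^{0.05}$ such that $\theta_{p'}-\theta_p$ is within $B\delta_1$ of $D_0$ whenever $p,p'$ lie in the same block.
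\end{lemma}

\begin{proof}
Put $\ell=B^{0.01}$. Divide $[0,2\pi)$ into at most $1+2\pi\nu/\ell^2$ intervals of length at most $\ell^2/\nu$. Consider the top crests whose imaginary parts lie in one interval. If $p$ is any one of them, then by \eqref{shift} they all have the form $Z_p(2\pi ij)$ with $|j|\le\ell^2/4$.

If any two of these indices differ by more than $\ell$, there are at most $\ell$ such crests. We make each of them a block.

Otherwise we can choose $p$ so that $p'=Z_p(2\pi ia)$ is also a top crest, with $1\le a\le\ell$. Write $Z=Z_p$. By \eqref{shift},
\[
2Y_p(\zeta)=Z(\zeta)+Z^*(\zeta),\qquad
2Y_{p'}(\zeta+2\pi ia)=Z(\zeta+4\pi ia)+Z^*(\zeta).
\]
Subtracting and using \eqref{common}, we obtain, for $|\zeta|\le B^{0.1}/2$,
\begin{equation}\label{reflection}
Z(\zeta+4\pi ia)-Z(\zeta)=2\bigl(Y(\zeta+2\pi ia)-Y(\zeta)\bigr)+O(\delta_1).
\end{equation}
Group the top crests $Z(2\pi ij)$ of this interval into blocks according to $j\bmod2a$. For two indices $j,j'$ in one block, summing at most $\ell^2$ instances of \eqref{reflection} gives
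\[
Z(\xi+2\pi ij')-Z(\xi+2\pi ij)=\alpha(a,j,j')+O(\ell^2\delta_1).
\]
Here $\alpha(a,j,j')$ is expressed in terms of $Y$ and $\xi$ alone, so it does not depend on the interval.

Let $D_0$ consist of $0$ and the numbers $\im\alpha(a,j,j')$. Then $|D_0|\le\ell^5$. Each block has at most $\ell^2$ elements, and there are at most $2\ell(1+2\pi\nu/\ell^2)\le B^{0.992}$ blocks.
\end{proof}

The reflection of the logarithmic derivative used here is related to a device from the study of exact maximum modulus points; compare \cite{Li}.

\subsection{Many sections are small}
Fix $\theta_*$ with $\re G(y+i\theta_*)=V(y)$. Put $z_*=e^{y+i\theta_*}$, and abbreviate $V(y)$ to $V$.

If $m\le Q$, put $q=m$.

If $m>Q$, consider the elements of $D_0$ together with one number $\theta_p-\theta_*$ from each block. Dirichlet's simultaneous approximation theorem gives an integer
\[
1\le q\le\lceil B\rceil^{B^{0.992}+B^{0.05}}\le Q
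\]
such that each of these numbers is within $2\pi/(Bq)$ of $(2\pi/q)\Z$. In this case Lemma~\ref{structure} and \eqref{near} show that every high point $y+i\theta$ satisfies
\begin{equation}\label{lattice}
\operatorname{dist}\Bigl(\theta-\theta_*,\frac{2\pi}q\Z\Bigr)\le\varphi_0:=\frac{20}{Bq}.
\end{equation}

In both cases let $\mu_q$ be the group of $q$-th roots of unity. For $s\in\Z/q\Z$ define the section
\[
F^{[s]}(z)=\sum_{n\equiv s\ (q)}A_nz^n=\frac1q\sum_{\omega\in\mu_q}\omega^{-s}F(\omega z).
\]

\begin{lemma}\label{sections}
For at least $(1-\eps-2B^{-1/2})q$ residues $s$,
\begin{equation}\label{smallsection}
|F^{[s]}(z)|\le\exp(V-\delta^6N)\qquad(|z|\le e^y).
\end{equation}
\end{lemma}

\begin{proof}
If $m\le Q$ and $s\notin S$, then (B) gives $|F^{[s]}|\le\sum_ne^{-n(x-y)}\le B$ on this disc. This suffices, since $V\ge N/2$.

Now let $m>Q$. Use Cauchy's inequality on the circles $|z|=e^{y\pm\delta^3}$, together with \eqref{Pbound} and \eqref{quadratic}. For $n\notin I$ this gives
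\[
|A_n|e^{ny}\le\exp\bigl(V+\Pi-|n-t|\delta^3+B\nu^2N\delta^6\bigr)
\le\exp\bigl(V+\Pi-\tfrac12|n-t|\delta^3\bigr).
\]
Hence
\begin{equation}\label{tail}
\sum_{n\notin I}|A_n|e^{ny}\le\exp(V-\delta^5N/3).
\end{equation}

Put $L=\lceil W/(q\sqrt B)\rceil$, so that $\delta^3N\le L\le W$. Call a residue class \emph{good} if it contains at least $L$ null indices in $I$. Every other class contains at least $(2W/q)(1-B^{-1/2})$ indices in $I$ that are not null. By (Y3), at least $(1-\eps-2B^{-1/2})q$ classes are good.

Let $s$ be good, and define the entire function
\[
\Phi(\zeta)=e^{-V-\Pi}\frac q{2\pi}\int_{-\varphi_0}^{\varphi_0}F^{[s]}(z_*e^{i\varphi})e^{-i\zeta\varphi}\,d\varphi .
\]
Then $|\Phi(\zeta)|\le e^{\varphi_0|\im\zeta|}$. For an index $n\equiv s\pmod q$, the same expression with the integral taken over $[-\pi/q,\pi/q]$ equals $e^{-V-\Pi}A_nz_*^n$. On the omitted part of that interval, \eqref{lattice} gives $|F^{[s]}|\le\exp(V+\Pi-\delta N)$. Thus
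\begin{equation}\label{interpolates}
|\Phi(n)-e^{-V-\Pi}A_nz_*^n|\le e^{-\delta N}\qquad(n\equiv s\ (\mathrm{mod}\ q)).
\end{equation}
In particular, $|\Phi|\le2e^{-\delta N}$ at $L$ distinct integers of $I$.

On $I$, the Lagrange polynomial interpolating $\Phi$ at these integers is bounded by
\[
2Le^{-\delta N}(2W)^L\le e^{-\delta N/2},
\]
because $L\log(2W)\le(B+1)\delta^2N$. Hermite's remainder formula on the circle $|\zeta-t|=5W$ bounds the interpolation error on $I$ by
\[
\tfrac54e^{5\varphi_0W}2^{-L}\le\tfrac54e^{100L/\sqrt B}\,2^{-L}\le e^{-L/2}.
\]
By \eqref{interpolates}, therefore,
\[
|A_n|e^{ny}\le3\exp(V+\Pi-\delta^3N/2)\qquad(n\in I,\ n\equiv s\ (\mathrm{mod}\ q)).
\]
Summing over these indices and adding \eqref{tail} proves \eqref{smallsection}.
\end{proof}

\subsection{Proof of Proposition~\ref{start}}
Put $\lambda=\delta^7N$. The largest of the $q$ numbers $\re h(\omega z_*)$, $\omega\in\mu_q$, is $V$. So for some integer $j$ with $0\le j<q$, none of them lies in the open interval $(V-(j+1)\lambda,V-j\lambda)$. Define
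\[
U_0=\{\omega\in\mu_q:\re h(\omega z_*)\ge V-j\lambda\}.
\]
Note that $1\in U_0$ and $(j+1)\lambda\le\delta^6N$.

For $\omega\in U_0$, the point $y+i(\theta_*+\arg\omega)$ is high. Assign to $\omega$ a top crest $p$ with $\theta_p$ within $\delta^{1/3}$ of this angle, modulo $2\pi$. The angles of distinct elements of $\mu_q$ differ by at least $2\pi/Q$, so the assignment is injective. Thus $U_0$ inherits blocks from Lemma~\ref{structure}, and (i) holds.

A ratio within a block belongs to $\mu_q$ and is within $2B\delta_1$ of $e^{i\alpha}$ for some $\alpha\in D_0$. Each $\alpha$ allows at most one such root of unity. This proves (ii).

Let $\cW\subset\C^{\mu_q}$ be spanned by the orthonormal vectors $q^{-1/2}(\omega^{-s})_\omega$ for which $s$ satisfies \eqref{smallsection}. For $v\in\cW$ and $|z|\le e^y$,
\begin{equation}\label{fullrelation}
\Bigl|\sum_{\omega\in\mu_q}v_\omega F(\omega z)\Bigr|\le q|v|\exp(V-\delta^6N).
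\end{equation}
Consider the restriction map $v\mapsto v^+$ from $\cW$ to $\C^{U_0}$. It has at most $|U_0|$ nonzero singular values, all at most $1$, and their squares have sum $|U_0|\dim\cW/q$. Hence $|v^+|\ge|v|/B$ on a subspace $\cW_1$ with
\[
\dim\cW_1\ge|U_0|\Bigl(\frac{\dim\cW}q-B^{-2}\Bigr)\ge(1-\eps-B^{-0.4})|U_0|.
\]

Put $z_0=(1-2r_0e^{-y})z_*$. The disc $|z-z_0|\le2r_0$ lies in $|z|\le e^y$ and within $4r_0$ of $z_*$. In \eqref{fullrelation}, estimate the terms with $\omega\notin U_0$ by \eqref{Pbound} and \eqref{local}. For $v\in\cW_1$ we obtain, on this disc,
\[
|F_{v^+}(z)|\le|v|\exp\bigl(2\Pi+V-(j+1)\lambda\bigr)
\le e^{-\lambda/2}|v^+|\min_{\omega\in U_0}|e^{h(\omega z_0)}|.
\]
Lemma~\ref{transport} now gives the first inequality in (iii), with $T_0=\delta^8N\ge e^{B_*}$.

Finally, $b_{U_0}(y_0)\le\log N+1$, and $y_0$ exceeds $x-\Delta/2$ by at least $\Delta/6$. By \eqref{shrink},
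\[
b_{U_0}(x-\Delta/2)\le\log N+1-B^{0.999}/18\le\log T_0 .
\]
This completes the proof of Proposition~\ref{start}.\qed

\section{From relations to a symmetric factor}\label{factor}

We next pass to a subset of $U_0$ on which the rotations of $h$ differ little, keeping almost the same proportion of relations.

\begin{proposition}\label{peeling}
There are a nonempty set $U\subset U_0$ and a number $T\ge e^{B_*}B^{-20}$ such that
\[
\rel(U,T)\ge(1-\eps-B^{-0.01})|U|,\qquad b_U(x-0.6\Delta)\le B_* .
\]
\end{proposition}

Each use of Lemma~\ref{splitting} costs about $x(\log B)/B$ in logarithmic radius. So we cannot afford to remove the elements of $U_0$ one at a time. The block structure reduces the number of steps to $O(B^{0.992})$.

\begin{proof}
We construct successive quadruples $(U,y,T,\kappa)$, with $\emptyset\ne U\subset U_0$, such that
\begin{equation}\label{invariant}
T\ge e^{B_*}B^{-20},\qquad b_U(y)\le\log(B^{20}T),\qquad\rel(U,T)\ge(1-\kappa)|U|.
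\end{equation}
The first is $(U_0,x-\Delta/2,T_0,\eps+B^{-0.4})$. The blocks of $U$ are its nonempty intersections with the blocks of $U_0$.

For $\sigma\in D$ put $u_\sigma(z)=h(\sigma z)-h(z)$. Let $\mathcal R$ be the set of points of $[x-\Delta,x-\Delta/5]$ that are regular for every $u_\sigma$. By Lemma~\ref{WV}(i), its complement in this interval has measure at most $22xB^{-0.249}=o(\Delta)$. Put $s_0=100x(\log B)/B$.

\medskip
\emph{One step.} Given $(U,y,T,\kappa)$, choose $y'\in\mathcal R$ with $y'\le y-s_0$, within $s_0$ of the supremum of all such points. We check below that such points exist. By \eqref{shrink} and \eqref{invariant},
\[
b_U(y'+2/B)\le\log(B^{20}T)-33\log B\le\log(T/B^4).
\]
If $b_U(y')\le B_*$, stop. Otherwise put $M=\exp b_U(y')>e^{B_*}$.

Suppose that $U$ has a cut of width $M/B^9$ at a point of $|z|=e^{y'}$. By Lemma~\ref{splitting}, one of its two parts $U'$ satisfies $\rel(U',M/B^{16})\ge(1-\kappa)|U'|$. Then $(U',y',M/B^{16},\kappa)$ satisfies \eqref{invariant}. We refer to this as \emph{using the cut}.

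By \eqref{realpart}, there is a point $z_0$ on this circle at which two of the numbers $\re h(\omega z_0)$, $\omega\in U$, differ by at least $M/B^3$. Since $|U|\le B^2$, there is a cut of width $M/B^5$ at $z_0$. Call it the \emph{basic cut}.

Say that $\sigma\in D$ \emph{occurs} in a block if the block contains a pair $\omega,\sigma\omega$. Call $\sigma$ \emph{active} if it occurs in a block of $U$ and $b_{u_\sigma}(y')\ge\log(M/B^6)$. Apply the first of the following cases that holds.

\smallskip
\emph{Case 1: $|U|<B^{0.99}$.} Use the basic cut. This removes at least one element, so the case arises at most $B^{0.99}$ times.

\smallskip
\emph{Case 2: no $\sigma$ is active.} Use the basic cut. Within a block the values $h(\omega z_0)$ differ by less than $M/B^6$, so the cut divides no block. The number of blocks therefore decreases. This case arises at most $B^{0.992}$ times.

\smallskip
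\emph{Case 3: some active $\sigma$ occurs in at least $B^{0.9}$ blocks.} Apply Lemma~\ref{WV} to $u_\sigma$ at a point $z_1$ of maximum modulus on $|z|=e^{y'}$. With $\nu_\sigma=b_{u_\sigma}'(y')$ we get
\[
u_\sigma(z_1e^{i\varphi})=(1+o(1))u_\sigma(z_1)e^{i\nu_\sigma\varphi}
\qquad(|\varphi|\le\min\{\rho/5,\pi\}).
\]
This interval contains a full period of $e^{i\nu_\sigma\varphi}$, since $\nu_\sigma\ge1$ and $\rho\nu_\sigma\ge B^{0.3}/3$. Hence $|\re u_\sigma|\ge M/B^7$ on a subset of the circle of angular measure at least $cB^{-0.7}$.

Choose one pair $\omega,\sigma\omega$ from each block in which $\sigma$ occurs. These pairs are disjoint. Averaging over the circle gives a point $z_2$ at which at least $cB^{0.2}$ of the pairs satisfy
\[
|\re h(\sigma\omega z_2)-\re h(\omega z_2)|=|\re u_\sigma(\omega z_2)|\ge M/B^7 .
\]
Order $U$ by the value of $\re h(\omega z_2)$. One of these pairs avoids both the first and the last $\lceil B^{0.1}\rceil$ elements. Between its two members there is a cut of width $M/B^9$, with at least $B^{0.1}$ elements on each side. Use this cut. This case arises at most $|U_0|/B^{0.1}\le B^{0.902}$ times.

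\smallskip
\emph{Case 4: none of the above.} Choose an active $\sigma$ and delete all blocks in which it occurs. Keep $T$, and replace $y$ by $y'$. We have deleted at most $B^{0.92}$ out of at least $B^{0.99}$ elements. Intersecting the space of relations with a coordinate subspace shows that $|U|-\rel(U,T)$ does not increase. So \eqref{invariant} holds with $\kappa$ replaced by $\kappa(1+2B^{-0.07})$. The ratio $\sigma$ never occurs again, so this case arises at most $B^{0.05}$ times.

\medskip
\emph{Total losses.} There are at most $2B^{0.992}$ steps. In each step $y$ decreases by at most $2s_0$ plus the length of an interval disjoint from $\mathcal R$. These intervals do not overlap. The total decrease of $y$ is therefore at most
\[
4B^{0.992}s_0+22xB^{-0.249}=o(\Delta).
\]
By induction, the points $y'$ exist and satisfy $y'\ge x-0.6\Delta$. The total increase of $\kappa$ is $O(B^{-0.02})$. When the procedure stops, $U$ and $T$ have the required properties.
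\end{proof}

\begin{proof}[Proof of Proposition~\ref{reduction}]
Take $U$ and $T$ from Proposition~\ref{peeling}. The ratios of elements of $U$ generate a group $\mu_{\tilde m}$, where $\tilde m$ divides $q$. Put
\[
h_0(z)=\frac1{\tilde m}\sum_{\omega\in\mu_{\tilde m}}h(\omega z),\qquad \tilde h=h-h_0 .
\]
Thus $\tilde h$ is obtained from $h$ by deleting the terms whose exponents are divisible by $\tilde m$.

\smallskip
\emph{Growth.} Each element of $\mu_{\tilde m}$ is a product of at most $\tilde m\le Q$ ratios of elements of $U$. By telescoping,
\[
b_{\tilde h}(x-0.6\Delta)\le B_*+B^{0.994}.
\]
Since $\tilde x+1/B\le x-0.9\Delta$, inequality \eqref{shrink} gives
\begin{equation}\label{newgrowth}
b_{\tilde h}(\tilde x+1/B)\le B_*+B^{0.994}-\tfrac1{10}B^{0.999}\le B_*-24\log B\le\log(T/B^4).
\end{equation}
In particular $b_{\tilde h}(\tilde x)\le B_*\le(1-\gamma)B$.

\smallskip
\emph{Condition \textup{(A)}.} The newly deleted exponents are positive multiples of $\tilde m$. If $m\le Q$, then $\tilde m$ divides $q=m$, so the previously deleted exponents still satisfy (A). If $m>Q$, the previously deleted exponents all exceed $Q\ge\max\{\tilde m,x\}$. So (A) holds in both cases.

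\smallskip
\emph{Condition \textup{(B)}.} Let $\cW\subset\C^U$ satisfy \eqref{reldef} and have dimension $\rel(U,T)$. Put $\hat v(n)=\sum_{\omega\in U}v_\omega\omega^n$, so that $F_v(z)=\sum A_n\hat v(n)z^n$. Let $w(n)$ be the squared norm of the functional $v\mapsto\hat v(n)$ on $\cW$.

The set $U$ lies in one coset of $\mu_{\tilde m}$. Hence $|\hat v(n)|$ and $w(n)$ depend only on $n\bmod\tilde m$. The Cauchy--Schwarz inequality and orthogonality of characters give
\[
w(s)\le|U|,\qquad\sum_{s\bmod\tilde m}w(s)=\tilde m\dim\cW .
\]
Define $\tilde S=\{s:w(s)<1/B\}$. Then $\tilde m\dim\cW\le(\tilde m-|\tilde S|)|U|+\tilde m/B$, and so
\[
|\tilde S|\le(\eps+B^{-0.01}+B^{-1})\tilde m\le\tilde\eps\,\tilde m .
\]

Let $s\notin\tilde S$, and choose a unit vector $v\in\cW$ with $|\hat v(s)|^2\ge1/B$. Parseval's identity for $F_v$ gives
\[
\sum_{n\equiv s\ (\tilde m)}|A_n|^2\le Be^{-2T}.
\]
Write $Pe^{\tilde h}=Fe^{-h_0}=\sum\tilde A_nz^n$. The factor $e^{-h_0}$ is a function of $z^{\tilde m}$ and is bounded by $C$ on the unit disc. Multiplication by it preserves residue classes modulo $\tilde m$, and increases $H^2$ norms by a factor of at most $C$. Hence
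\[
|\tilde A_n|\le C\sqrt B\,e^{-T}\le e^{-T/2}\qquad(n\bmod\tilde m\notin\tilde S).
\]
On the other hand, \eqref{Pbound}, \eqref{newgrowth} and Cauchy's inequality give
\[
|\tilde A_n|e^{n(\tilde x+1/B)}\le\exp(2T/B^4).
\]
Take the weighted geometric mean of these two bounds, giving the first the weight $1/(B\tilde x+1)\ge1/(2B^2)$. For $n\bmod\tilde m\notin\tilde S$ we obtain
\[
|\tilde A_n|e^{n\tilde x}\le\exp\Bigl(-\frac T{4B^2}+\frac{2T}{B^4}\Bigr)\le e^{-\tilde x}.
\]
This is (B). Proposition~\ref{reduction}, and with it Theorem~\ref{main}, is proved.
\end{proof}

\section{Sharpness}\label{sharp}

\subsection*{Upper density cannot be replaced by lower density}
We construct polynomials $p_j$ with no zeros in $|z|\le j$, starting from $p_1(z)=1+z/2$. Given $p_j$, let $L_j$ be the Taylor polynomial of $\log p_j$ of degree $n_j$. Choose the $n_j$ increasing, with $n_j>j\deg p_j$, and so large that $|e^{L_j}-p_j|<2^{-j}$ on $|z|\le j$. A sufficiently long Taylor polynomial $p_{j+1}$ of $e^{L_j}$ has no zeros in $|z|\le j+1$ and satisfies
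\[
|p_{j+1}-p_j|<2^{-j}\quad(|z|\le j),\qquad p_{j+1}=p_j+O(z^{n_j+1}).
\]
The limit $f(z)=1+z/2+\cdots$ is entire, and it has no zeros by Hurwitz's theorem. Its coefficients vanish for $\deg p_j<n\le n_j$. So $\Lambda(f)$ has lower density $0$, while its upper density is $1$ by Corollary~\ref{zerofree}.

\subsection*{The condition $k>\ord P$ cannot be relaxed to $k\ge\ord P$}
The function $\cos z=(e^{-z}\cos z)\,e^z$ has $\ord P=k=1$, but $\bar d(\cos)=\frac12$.

\subsection*{Deficient values}
By Murai's example \cite{Mu}, ``Borel exceptional value'' cannot be replaced by ``deficient value'' in Corollary~\ref{FP}.

\begin{thebibliography}{99}

\bibitem{Be} W. Bergweiler, \emph{The size of Wiman--Valiron disks}, arXiv:0901.2690.

\bibitem{BRS} W. Bergweiler, P. J. Rippon and G. M. Stallard, \emph{Dynamics of meromorphic functions with direct or logarithmic singularities}, Proc. London Math. Soc. 97 (2008), 368--400.

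\bibitem{Bi} M. Biernacki, \emph{Sur les \'equations alg\'ebriques contenant des param\`etres arbitraires}, Bull. Int. Acad. Polon. Sci. Lett. S\'er. A (1927), 541--685.

\bibitem{EP} T. F. Bloom, \emph{Erd\H{o}s Problem 517}, \texttt{www.erdosproblems.com/517}.

\bibitem{Fe} L. Fej\'er, \emph{\"Uber die Wurzel vom kleinsten absoluten Betrage einer algebraischen Gleichung}, Math. Ann. 65 (1908), 413--423.

\bibitem{Fu} W. H. J. Fuchs, \emph{Proof of a conjecture of G. P\'olya concerning gap series}, Illinois J. Math. 7 (1963), 661--667.

\bibitem{Ha72} W. K. Hayman, \emph{Angular value distribution of power series with gaps}, Proc. London Math. Soc. (3) 24 (1972), 590--624.

\bibitem{HL} W. K. Hayman and E. F. Lingham, \emph{Research Problems in Function Theory}, Fiftieth Anniversary Edition, Springer, 2019; arXiv:1809.07200.

\bibitem{Le} B. Ya. Levin, \emph{Distribution of Zeros of Entire Functions}, revised edition, Amer. Math. Soc., 1980.

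\bibitem{Li} Y. Li, \emph{Maximum-modulus points on concentric circles}, arXiv:2610.15067.

\bibitem{Ma} A. J. Macintyre, \emph{Wiman's method and the ``flat regions'' of integral functions}, Quart. J. Math. Oxford 9 (1938), 81--88.

\bibitem{Mu} T. Murai, \emph{The deficiency of entire functions with Fej\'er gaps}, Ann. Inst. Fourier 33 (1983), no.~3, 39--58.

\bibitem{PP} A. Pfluger and G. P\'olya, \emph{On the power series of an integral function having an exceptional value}, Proc. Cambridge Philos. Soc. 31 (1935), 153--155.

\bibitem{Po} G. P\'olya, \emph{Untersuchungen \"uber L\"ucken und Singularit\"aten von Potenzreihen}, Math. Z. 29 (1929), 549--640.

\end{thebibliography}

\end{document}
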